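# Exact Aging Exponents in the Energy Landscape of a Mean-Field Glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study analytically the aging of the spherical $p$-spin glass, $p\ge3$, quenched from infinite to zero temperature. With no assumption on the long-time solution of the mean-field equations, we prove that: *i*) the energy approaches the threshold as $t^{-2/3}$ and the saddle order decays as $1/t$, with matching upper and lower bounds; *ii*) the configuration at a waiting time $t_w$ is forgotten at least as fast as a power of $t_w/t$; *iii*) the system advances by steps whose mean squared length per unit time is of order $1/t$. Over many steps the mean square displacement lies between two linear functions of the lag, with slopes of order $t^{-1}$ and $t^{-17/18}$. An inverse-age law, of the kind inferred in simulations from jumps between minima, is thus derived from a microscopic dynamics that never reaches a minimum.

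---

A glass keeps evolving long after it has been prepared. Its energy drifts downward, and its correlation functions decay more slowly as it gets older [1]. One way to describe this evolution is to follow the minima [2] and the saddles [3] of the potential energy that the system visits. In simulations of a Lennard-Jones glass of 256 particles, Angelani, Di Leonardo, Parisi and Ruocco [4] found a descent through saddles of decreasing energy and order, followed after a time $t_c$ by motion among minima. They described the second regime as a random walk with squared step $d_0^2$ and jump rate $c/t$, which gives a mean square displacement (MSD) $d_0^2c\log(t/t_w)$. That rate was measured rather than derived, and no law was given for the decay of the saddle order. Rates proportional to $1/t$ are known in record and waiting-time models [5], where the stochastic rules are postulated. Power-law relaxation is well documented in quenched liquids, but its origin is still debated [6,7].

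The same questions can be asked in the spherical $p$-spin model, the standard mean-field model of a structural glass [8,9]. Cugliandolo and Kurchan [9] constructed its asymptotic aging solution by assuming that every past configuration is eventually forgotten (weak ergodicity breaking). Kurchan and Laloux [10] related the slowing down to the loss of unstable directions. This asymptotic theory, including its recent extensions [11], is invariant under reparametrizations of time and therefore gives no rates. Numerical solutions at zero temperature indicate an excess energy close to $t^{-2/3}$ [12,13], and Folena and Zamponi [13] conjectured that this exponent is exact for $p=3$. It follows heuristically if one assumes that the relaxation time is the inverse of the fraction of unstable modes (see the account in [7]).

Aging has been established exactly for $p=2$ [14], where the landscape is simple. For $p\ge3$ there are non-sharp differential inequalities for the energy [15]. Sellke [16] proved that Langevin dynamics attains the threshold energy in the low-temperature limit. His theorem gives no relaxation exponent and leaves the case of gradient descent open.

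In this Letter we prove the $2/3$ conjecture for every $p\ge3$, together with the $1/t$ law for the saddle order and weak ergodicity breaking. We then derive the inverse-age law for the elementary steps and bound the MSD on both sides. To our knowledge none of these statements had been proved for $p\ge3$. The method is to rewrite the dynamics as a gradient flow with no disorder and no memory, in which all coordinates are non-negative.

The model has $N$ real spins with $|\sigma|^2=N$. Its energy $H$ is a centered Gaussian homogeneous polynomial of degree $p$, with covariance $N(\sigma\cdot\sigma'/N)^p/[p(p-1)]$. We put $m=p-2$. The spins start from a uniformly random point and follow $\dot\sigma=-\nabla H-\mu\sigma$, where $\mu$ enforces the constraint. For $N\to\infty$ and $t\ge s$, the response $R$, the correlation $C$ and the energy per spin $e$ obey [8,9,13]

$$\partial_tR(t,s)=-\mu(t)R(t,s)+\int_s^t\Sigma(t,t')R(t',s)\,dt', \tag{1}$$

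$$\partial_tC(t,s)=-\mu(t)C(t,s)+\int_0^t\Sigma(t,t')C(t',s)\,dt'+\int_0^s\frac{C(t,t')^{m+1}}{m+1}R(s,t')\,dt', \tag{2}$$

$$\mu(t)=-p\,e(t)=\frac{p}{m+1}\int_0^tC(t,s)^{m+1}R(t,s)\,ds . \tag{3}$$

Here $\Sigma=C^mR$, $C$ is symmetric, and $C(t,t)=R(t,t)=1$. These are the zero-temperature form of the equations established in [16,17]. They are causal with polynomial nonlinearities, so their solution is unique by Gronwall's lemma. All our results are theorems about this solution.

For $N\to\infty$ the spectrum of the Hessian on the sphere is a semicircle of radius 2 centered at $-pH/N$ [10]. This holds at all points simultaneously, because deviations at one point have probability exponentially small in $N^2$ (see the covering argument in [18]). The threshold energy is therefore $e_{th}=-2/p$. With $\delta=2-\mu=p(e-e_{th})$, the fraction of negative eigenvalues at the instantaneous configuration is

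$$n_s=\frac1{2\pi}\int_{2-\delta}^{2}\sqrt{4-z^2}\,dz . \tag{4}$$

We call $n_s$ the saddle order, since it is also the order per spin of any stationary point with the same energy.

We write $A\lesssim B$ if $A\le KB$ with $K$ depending only on $p$, and $A\asymp B$ if also $B\lesssim A$. The symbol $O(\cdot)$ has the same uniformity. Let $\hat t=1+t$. For all $t\ge t_w\ge0$ we shall prove

$$e(t)-e_{th}\asymp\hat t^{-2/3},\qquad n_s(t)\asymp\hat t^{-1}, \tag{5}$$

$$0\le C(t,t_w)\lesssim(\hat t_w/\hat t)^{2/(3p)} . \tag{6}$$

The MSD is $r^2(t,t_w)=2[1-C(t,t_w)]$. Let $\overline{r^2}(\tau;t)$ be the average of $r^2(t_w+\tau,t_w)$ over $t_w\in[t,\Lambda t]$. We shall prove that there are constants $\Lambda\ge3$ and $\kappa,K_0>0$, depending only on $p$, such that for $t\ge1$

$$\overline{r^2}(\tau;t)\asymp\tau^2t^{-5/3}\qquad(0<\tau\le\kappa t^{2/3}), \tag{7}$$

$$\frac{\tau}{t}\lesssim\overline{r^2}(\tau;t)\lesssim\frac{\tau}{t^{17/18}}\qquad(K_0t^{7/9}\le\tau\le t). \tag{8}$$

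We begin by removing the memory from Eqs. (1)–(3). Consider the finite ordered rooted trees in which each vertex has either $0$ or $m+1$ children. Let them label an orthonormal basis of a real Hilbert space, and let $o$ be the one-vertex tree. Tree bases are familiar from the analysis of iterative algorithms [19], and forms similar to the one below occur in the spectral theory of hypertrees [20].

Attaching $m+1$ trees to a new root defines an isometry $S$ from the $(m+1)$th tensor power of this space onto $o^\perp$. Define

$$\eta(x)=\frac{Sx^{\otimes(m+1)}}{\sqrt{m+1}},\qquad P(x)=\langle x,\eta(x)\rangle,$$

and let $V_x$ be the derivative of $\eta$ at $x$. Note that $V_x^*o=0$. With $C=\langle x,y\rangle$, the isometry property and its first two derivatives give

$$\begin{aligned}
\langle\eta(x),\eta(y)\rangle&=C^{m+1}/(m+1),\\
V_x^*\eta(y)&=C^my,\\
\langle V_xa,V_yb\rangle&=C^m\langle a,b\rangle+mC^{m-1}\langle a,y\rangle\langle x,b\rangle .
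\end{aligned} \tag{9}$$

Let $x(t)$ be the gradient ascent of $P$ on the unit sphere:

$$\dot x=v:=\eta(x)+V_x^*x-\mu x,\qquad\mu=pP(x),\qquad x(0)=o. \tag{10}$$

The vector field is Lipschitz on the sphere, so the flow exists for all times. Call a vector *positive* if all its coordinates are non-negative. The polynomial map $\eta(x)+V_x^*x$ has non-negative coefficients. Picard iteration with the integrating factor $e^{\int\mu}$ then shows that $x(t)$ is positive and that $\langle o,x(t)\rangle>0$.

To see that this flow solves the model, set $C(t,s)=\langle x(t),x(s)\rangle\in[0,1]$ and define $R$ by Eq. (1). Iterating that equation with the same integrating factor shows that $R$ is non-negative and is bounded by the solution for $C\equiv1$ [17,21]:

$$0\le R(t,s)\le e^{-\int_s^t\mu}\;\frac{I_1(2(t-s))}{t-s}, \tag{11}$$

where $I_1$ is the modified Bessel function. We claim that

$$x(t)=R(t,0)\,o+\int_0^tR(t,s)\,\eta(x(s))\,ds. \tag{12}$$

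Call the right side $\tilde x(t)$. By Eq. (1), its derivative is $\eta(x)-\mu\tilde x+\int_0^t\Sigma(t,s)\tilde x(s)ds$. By Eq. (9),

$$V_{x(t)}^*\tilde x(t)=\int_0^t\Sigma(t,s)x(s)\,ds .$$

The difference $\Delta=x-\tilde x$ therefore obeys $\dot\Delta=(V_x^*-\mu)\Delta+\int_0^t\Sigma(t,s)\Delta(s)ds$ with $\Delta(0)=0$, so it vanishes.

The scalar product of Eq. (10) with $x(s)$ is now Eq. (2). The scalar product of Eq. (12) with $\eta(x(t))$ gives Eq. (3). We have thus constructed the solution of Eqs. (1)–(3), and

$$e=-P,\qquad\dot\delta=-p\|v\|^2,\qquad\delta(0)=2,\qquad r^2(t,s)=\|x(t)-x(s)\|^2 . \tag{13}$$

The energy is controlled by the *depth* of the trees, that is, the largest distance from the root to a leaf. Let $x_k$ and $\eta_k$ be the parts of $x$ and $\eta(x)$ of depth $k$. Define

$$q_k=\sum_{j\le k}\|x_j\|^2,\qquad\psi_k^2=1-q_{k-1},\qquad\lambda_k=q_k^{m/2},\qquad\xi_{k+1}=x_{k+1}-\frac{\eta_{k+1}}{\lambda_k},$$

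with $q_{-1}=0$. The part of $\eta(x)$ of depth at most $k+1$ is $\eta(x_0+\dots+x_k)$. Hence, with $g_k=\sum_{j\le k}\langle x_j,y_j\rangle$, Eq. (9) gives

$$\langle\eta_{k+1}(x),\eta_{k+1}(y)\rangle=\int_{g_{k-1}}^{g_k}g^m\,dg . \tag{14}$$

Now sum over $k\ge0$ the identity

$$2\langle x_{k+1},\eta_{k+1}\rangle=\lambda_k\|x_{k+1}\|^2+\lambda_k^{-1}\|\eta_{k+1}\|^2-\lambda_k\|\xi_{k+1}\|^2,$$

and subtract the result from $4/p=2\int_0^1q^{m/2}dq$. This yields the exact sum rule

$$\frac{2\delta}{p}=\sum_{k\ge0}\left\{\lambda_k\|\xi_{k+1}\|^2+\int_{q_{k-1}}^{q_k}\Big[\big(q^{m/2}-\lambda_{k-1}\big)+q^{m/2}\Big(1-\frac{q^{m/2}}{\lambda_k}\Big)\Big]dq\right\}. \tag{15}$$

Every term is non-negative, and $q_0>0$, so $\delta>0$. The integral $\int_0^1q^{m/2}dq$ is the known algorithmic threshold [18,22]. What we need from Eq. (15) is the remainder.

On the upper half of the interval $[q_{k-1},q_k]$ we have

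$$q^{m/2}-\lambda_{k-1}\ge\tfrac12q^{m/2-1}(q-q_{k-1})\gtrsim q_k^{m/2-1}\|x_k\|^2 .$$

Therefore

$$\sum_{k\ge0}\Big(q_k^{p/2-2}\|x_k\|^4+\lambda_k\|\xi_{k+1}\|^2\Big)\lesssim\delta . \tag{16}$$

Since $q_k^{p/4}-q_{k-1}^{p/4}\lesssim q_k^{p/4-1}\|x_k\|^2$, the Cauchy–Schwarz inequality then gives

$$q_{k-1}^{p/2}\lesssim k\,\delta . \tag{17}$$

A configuration close to the threshold must thus be spread over at least of order $1/\delta$ depths.

We next show that positivity forces the energy to decrease at a definite rate. Take an integer $L\ge\pi/\sqrt\delta$ and a positive vector $u$, and put $\phi_n=\langle V_x^nu,x\rangle\ge0$. Because $V_x^*\eta(x)=x$, Eq. (10) implies

$$\langle V_x^nu,v\rangle=\phi_{n-1}+\phi_{n+1}-\mu\phi_n\qquad(n\ge1). \tag{18}$$

If $v$ vanished, $\phi_n$ would oscillate in sign, since $\mu<2$. To make this quantitative, let

$$Z_x=\sum_{n=1}^{L-1}\sin(\pi n/L)\,V_x^nu .$$

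Summation by parts, together with $2\cos(\pi/L)\ge2-\delta=\mu$, gives

$$\langle Z_x,v\rangle=(\phi_0+\phi_L)\sin\frac\pi L+\Big(2\cos\frac\pi L-\mu\Big)\sum_{n=1}^{L-1}\phi_n\sin\frac{\pi n}L\;\ge\;\frac2L\langle u,x\rangle . \tag{19}$$

Let $k$ be the last depth with $\psi_k^2\ge1/L$. Choose for $u$ the part of $x$ of depth at least $k$, normalized to one. Then $\langle u,x\rangle\ge L^{-1/2}$.

For $n\ge1$ the vector $V_x^nu$ is supported on depths larger than $k$, where $x$ has squared norm less than $1/L$. The last line of Eq. (9) therefore gives

$$\|V_xu\|^2\le1+m,\qquad\|V_x^{n+1}u\|^2\le(1+m/L)\|V_x^nu\|^2\quad(n\ge1).$$

Thus $\|V_x^nu\|\lesssim1$ for $n\le L$, and $\|Z_x\|\lesssim L$. Equation (19) now yields $\|v\|\gtrsim L^{-5/2}$. With $L=\lceil\pi/\sqrt\delta\rceil$ we obtain an inequality of Łojasiewicz type between force and energy,

$$\|v\|^2\gtrsim\delta^{5/2}. \tag{20}$$

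By Eq. (13), $d(\delta^{-3/2})/dt\gtrsim1$. This proves the upper bound $\delta\lesssim\hat t^{-2/3}$.

For the lower bound we limit the speed at which the depth can grow, using an exponential weight in the manner of Combes and Thomas [23]. By Eq. (14), the part of $\eta(x)$ of depth larger than $k$ has norm at most $\psi_k$. Equation (12) then gives

$$\psi_{k+1}(t)\le\int_0^tR(t,s)\psi_k(s)\,ds .$$

For $\theta>0$ one has $\int_0^\infty e^{-2\tau\cosh\theta}I_1(2\tau)\,d\tau/\tau=e^{-\theta}$. Starting from $\psi_0=1$, Eq. (11) and induction on $k$ give

$$\psi_k(t)\le\exp\Big[\int_0^t(2\cosh\theta-\mu(s))\,ds-k\theta\Big].$$

Choose $\theta=\hat t^{-1/3}$. By the upper bound on $\delta$, the integral is at most $K_1\hat t^{1/3}$, with $K_1$ depending only on $p$. Setting $k_t=\lceil(K_1+1)\hat t^{2/3}\rceil$, we find

$$\psi_{jk_t}(t)\le e^{-j}\qquad(j=0,1,2,\dots). \tag{21}$$

In particular $q_{k_t-1}(t)\ge1-e^{-2}$, so Eq. (17) gives $\delta\gtrsim1/k_t\gtrsim\hat t^{-2/3}$. Equation (4) gives $n_s\asymp\delta^{3/2}$, and both parts of Eq. (5) are proved.

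The loss of memory follows from the same estimates. Divide the depths into consecutive blocks of length $k_{t_w}$. On each block, bound the norm of $x(t)$ by Eq. (17) and that of $x(t_w)$ by Eq. (21). Then

$$C(t,t_w)\lesssim\sum_{j\ge0}\big[(j+1)\,k_{t_w}\,\delta(t)\big]^{1/p}e^{-j}\lesssim(\hat t_w/\hat t)^{2/(3p)},$$

which is Eq. (6). We use it to fix $\Lambda\ge3$ so that $r^2(t',s)\ge1$ whenever $t\ge1$, $s\le2t$ and $t'\ge(\Lambda-1)t$.

We now turn to the MSD, starting with short lags. Let $\ell(s)=\int_s^{s+\tau}\|v\|\,dt'$ be the length of the path. By Eq. (13), $\ell(s)^2\le\tau[\delta(s)-\delta(s+\tau)]/p$. Averaging over $s\in[t,\Lambda t]$ gives, for every $\tau$,

$$\overline{r^2}\le\overline{\ell^2}\lesssim\tau^2\delta(t)/t\lesssim\tau^2t^{-5/3}. \tag{22}$$

For the converse, let $\tau\le\kappa t^{2/3}$ with $\kappa\le1$. By Markov's inequality, at least half of the times $s\in[t,\Lambda t]$ satisfy $\ell(s)\lesssim\tau t^{-5/6}$. Fix such an $s$. Take $L=\lceil\pi/\sqrt{\delta(s+\tau)}\rceil\asymp t^{1/3}$, and construct $k$ and $u$ from $x=x(s)$ as above. Then $\varepsilon:=\ell(s)L^{1/2}\lesssim\kappa$, so we may assume $\varepsilon\le1/2$.

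Every point $y=x(s')$ with $s'\in[s,s+\tau]$ is within $\varepsilon L^{-1/2}$ of $x$. Hence $\langle u,y\rangle\ge L^{-1/2}/2$, and Eq. (19) gives $\langle Z_y,v(s')\rangle\ge L^{-3/2}$. The part of $y$ deeper than $k$ has norm at most $2L^{-1/2}$, so again $\|V_y^nu\|\lesssim1$ for $n\le L$.

To compare $Z_y$ with $Z_x$, let $a=V_x^nu$ and $b=V_y^nu$, with $1\le n\le L$. Their overlaps with $x$ and $y$ are $O(L^{-1/2})$. Expand $\|V_xa-V_yb\|^2$ by Eq. (9). Replacing $y$ by $x$ in the expansion, at fixed $a$ and $b$, changes it by $O(\varepsilon/L)$. Therefore

$$\|V_xa-V_yb\|^2\le(1+m/L)\|a-b\|^2+O(\varepsilon/L).$$

Since $\|V_xu-V_yu\|\lesssim\varepsilon$, iteration gives $\|a-b\|^2\lesssim\varepsilon$, and so $\|Z_x-Z_y\|\lesssim L\sqrt\varepsilon$. Integrating over $s'$,

$$\langle Z_x,x(s+\tau)-x(s)\rangle\ge\tau L^{-3/2}-O\big(L\sqrt\varepsilon\,\ell(s)\big)\ge\tau L^{-3/2}\big[1-O(\sqrt\kappa)\big].$$

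Choose $\kappa$ small and divide by $\|Z_x\|\lesssim L$. We get $r^2(s+\tau,s)\gtrsim\tau^2L^{-5}$, which completes the proof of Eq. (7).

Equation (7) identifies the elementary steps of the motion. The unstable edge of the Hessian spectrum is at $-\delta$, so the instability time of a saddle is $1/\delta\asymp t^{2/3}$. In a fixed small fraction of this time the system covers a mean squared distance of order $t^{-1/3}$. The squared step length per unit time is therefore of order $1/t$. This is the counterpart of the quantity $d_0^2c/t$ measured in [4].

It remains to see how displacements add up over longer lags. We shall show that, above the resolution $\delta^{1/3}$, squared displacements accumulate no faster than in a random walk. Precisely, let $z_0,\dots,z_n$ be points of the trajectory at times not earlier than $t$, and write $\delta=\delta(t)$. Then, uniformly in $n$,

$$\|z_n-z_0\|^2\lesssim\sum_{i=1}^n\big(\|z_i-z_{i-1}\|^2+\delta^{1/3}\big). \tag{23}$$

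The reason is that two nearby points almost coincide up to some depth and are almost orthogonal beyond it. Let $x,y$ be two such points of the trajectory, with $\|x-y\|^2\le D$. Assume that $\delta^{1/3}/D_0\le D\le D_0$, where $D_0$ is a small constant. Put $E=(\delta D)^{1/4}$, so that $E\le D_0^{3/4}D$ and $\delta\le E^3$. We claim that there is a depth $k_*\le\infty$ such that the parts $x',y'$ of depth at least $k_*$ satisfy

$$\|x'\|^2+\|y'\|^2\lesssim D,\qquad\langle x',y'\rangle\lesssim E,\qquad\|(x-x')-(y-y')\|^2\lesssim E+D^2 . \tag{24}$$

To prove this, set

$$b_k=\|x_k\|^2+\|y_k\|^2,\quad h_k=\langle x_k,y_k\rangle,\quad s_k=\sqrt{q_k(x)q_k(y)},\quad\gamma_k=s_k-g_k .$$

We have $0\le h_k\le b_k/2$. By the Cauchy–Schwarz inequality $s_k-s_{k-1}\ge h_k$, so $\gamma_k$ is non-negative and non-decreasing.

Let $j$ be the last depth with $\sum_{k\ge j}b_k\ge2D$. For $k\ge j$ both $q_k(x)$ and $q_k(y)$ exceed $1-2D\ge1/2$. Equation (16) then gives

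$$\sum_{k\ge j}\big(b_k^2+\|\xi_{k+1}(x)\|^2+\|\xi_{k+1}(y)\|^2\big)\lesssim\delta .$$

In particular $\sum_{k\ge j}b_k\le2D+O(\sqrt\delta)\lesssim D$.

By Eq. (14), $\|\eta_{k+1}(x)\|\le\lambda_k(x)\|x_k\|$ and $\langle\eta_{k+1}(x),\eta_{k+1}(y)\rangle\le g_k^mh_k$. The definition of $\xi$ therefore yields

$$h_{k+1}\le(g_k/s_k)^mh_k+\|\xi_{k+1}(x)\|\,\|y_{k+1}\|+\|x_k\|\,\|\xi_{k+1}(y)\| .$$

Since $m\ge1$ and $s_k\le1$, we have $(g_k/s_k)^m\le1-\gamma_k$. Summing from any $i\ge j$ gives

$$\sum_{k\ge i}\gamma_kh_k\lesssim b_i+\sqrt{\delta D}=b_i+E^2 . \tag{25}$$

Let $k_*$ be the first depth $k\ge j$ with $\gamma_k>E$, or $\infty$ if there is none. The first bound of Eq. (24) holds because $k_*\ge j$.

The second bound is immediate if $\sum_{k\ge k_*}b_k\le E$. Otherwise, let $l$ be the first depth at which $\sum_{k=k_*}^lb_k>E$. Since $\sum_{k\ge j}b_k^2\lesssim\delta$, some $i\in[k_*,l]$ has $b_i\lesssim\delta/E\le E^2$. The depths $k_*\le k<i$ contribute at most $E/2$ to $\langle x',y'\rangle$. The depths $k\ge i$, where $\gamma_k>E$, contribute $O(E)$ by Eq. (25).

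For the third bound, note that $2\sum_{k\ge j}h_k\ge\sum_{k\ge j}b_k-D\ge D$. For small $D_0$ the second bound then forces $k_*>j$, and so $\gamma_{k_*-1}\le E$. At $k=k_*-1$ (or in the limit, if $k_*=\infty$), the squared norm in question equals

$$\big(\sqrt{q_k(x)}-\sqrt{q_k(y)}\big)^2+2\gamma_k\lesssim D^2+E .$$

This proves Eq. (24).

Now take a third point $z$ with $\|z-y\|^2\le D$, and let $z'',y''$ be the parts given by Eq. (24) for the pair $z,y$. By positivity,

$$\langle x'-y',z''-y''\rangle\ge-\langle x',y\rangle-\langle y,z''\rangle=-\langle x',y'\rangle-\langle y'',z''\rangle\ge-O(E).$$

The remaining terms of $\langle x-y,z-y\rangle$ are $O(\sqrt{DE}+D^{3/2})$. Hence

$$\|x-z\|^2\le\|x-y\|^2+\|y-z\|^2+KD\big[(\delta/D^3)^{1/8}+D^{1/2}\big]. \tag{26}$$

Outside the assumed range of $D$ the bracket is bounded below by a positive constant. After enlarging $K$, Eq. (26) thus holds for every $D>0$ that bounds the two squared distances on its right side.

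We pass from three points to a chain by bisection, as in Frink's metrization argument [24]. Call the sum in Eq. (23) the weight $w$ of the chain. Let $F_j\ge1$ be the least constant such that $\|z_n-z_0\|^2\le F_jw$ for all chains with $w\le w_j:=2^j\delta^{1/3}$. Clearly $F_0=1$.

A chain with $w_{j-1}<w\le w_j$ splits into one link and two subchains, possibly empty, of weight at most $w/2$ each. Applying Eq. (26) twice with $D=2F_{j-1}w$ gives

$$F_j\le F_{j-1}\Big[1+K'\big(2^{-3j/8}+\sqrt{F_{j-1}w_j}\big)\Big].$$

Let $F=\exp(1+K'\sum_{i\ge1}2^{-3i/8})$. By induction, $F_j\le F$ as long as $K'\sum_{i\le j}\sqrt{Fw_i}\le1$. This condition holds whenever $w_j$ is below a constant $w_*$ depending only on $p$, which covers all chains with $w\le w_*/2$. For heavier chains Eq. (23) follows from $\|z_n-z_0\|^2\le2$. Equation (23) is proved.

Both sides of Eq. (8) now follow. For the upper bound, cut the path from $s$ to $s+\tau$ into $\lceil\ell(s)/\delta^{1/6}\rceil$ arcs of equal length. Equation (23) gives $r^2(s+\tau,s)\lesssim\delta^{1/6}\ell(s)$; if there is only one arc, this follows from $r^2\le\ell^2$. By Eqs. (5) and (22),

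$$\overline{r^2}\lesssim t^{-1/9}\,\tau\,t^{-5/6}=\tau\,t^{-17/18}.$$

For the lower bound, take $z_i=x(s+i\tau)$ with $s\in[t,t+\tau]$ and $n=\lfloor(\Lambda-1)t/\tau\rfloor$. Our choice of $\Lambda$ ensures that $\|z_n-z_0\|^2\ge1$. Moreover $n\delta^{1/3}\lesssim t^{7/9}/\tau\le1/K_0$. For $K_0$ large, Eq. (23) therefore gives $\sum_i\|z_i-z_{i-1}\|^2\gtrsim1$. Integrating over $s\in[t,t+\tau]$ yields $t\,\overline{r^2}\gtrsim\tau$, as claimed.

In conclusion, we have determined the exact exponents for the energy and the saddle order of an aging mean-field glass with a complex landscape. For every $p\ge3$: *i*) the excess energy is of order $t^{-2/3}$ and the saddle order is of order $1/t$; *ii*) weak ergodicity breaking holds, with a power-law bound; *iii*) the mean squared step length per unit time is of order $1/t$. The inverse-age law thus arises already in the regime of saddles, without minima or thermal activation.

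Several questions remain open. A factor $t^{1/18}$ separates the two sides of Eq. (8), so at long lags the logarithmic law of [4] is established only as a lower bound. The exponent in Eq. (6) is probably not optimal: it is $2/9$ for $p=3$, whereas the numerical value for $C(t,0)$ is close to $3/8$ [13]. We take $N\to\infty$ first, so the crossover to minima is not reached. Extrapolating Eq. (5) to $Nn_s\sim1$ would suggest $t_c\sim N$, which we have not proved. Finally, our results concern zero temperature and mean field, and the exponents need not carry over to finite-dimensional liquids, where simulations find a different decay of the unstable modes [7].

---

[1] J.-P. Bouchaud, L. F. Cugliandolo, J. Kurchan and M. Mézard, in *Spin Glasses and Random Fields*, edited by A. P. Young (World Scientific, 1998).

[2] F. H. Stillinger and T. A. Weber, Phys. Rev. A **25**, 978 (1982).

[3] L. Angelani *et al.*, Phys. Rev. Lett. **85**, 5356 (2000); K. Broderix *et al.*, *ibid.* **85**, 5360 (2000).

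[4] L. Angelani, R. Di Leonardo, G. Parisi and G. Ruocco, Phys. Rev. Lett. **87**, 055502 (2001); arXiv:cond-mat/0011519.

[5] P. Sibani and P. B. Littlewood, Phys. Rev. Lett. **71**, 1482 (1993); M. A. Lomholt, L. Lizana, R. Metzler and T. Ambjörnsson, *ibid.* **110**, 208301 (2013); C. Li *et al.*, arXiv:2607.25374.

[6] Y. Nishikawa, M. Ozawa, A. Ikeda, P. Chaudhuri and L. Berthier, Phys. Rev. X **12**, 021001 (2022).

[7] T. Qu, D. Pan and Y. Jin, arXiv:2607.25360.

[8] A. Crisanti, H. Horner and H.-J. Sommers, Z. Phys. B **92**, 257 (1993).

[9] L. F. Cugliandolo and J. Kurchan, Phys. Rev. Lett. **71**, 173 (1993).

[10] J. Kurchan and L. Laloux, J. Phys. A **29**, 1929 (1996).

[11] J. Lang, V. Citro, L. Leuzzi and F. Ricci-Tersenghi, arXiv:2608.20623.

[12] G. Folena, S. Franz and F. Ricci-Tersenghi, Phys. Rev. X **10**, 031045 (2020).

[13] G. Folena and F. Zamponi, SciPost Phys. **15**, 109 (2023).

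[14] L. F. Cugliandolo and D. S. Dean, J. Phys. A **28**, 4213 (1995); G. Ben Arous, A. Dembo and A. Guionnet, Probab. Theory Relat. Fields **120**, 1 (2001).

[15] G. Ben Arous, R. Gheissari and A. Jagannath, Commun. Math. Phys. **373**, 1011 (2020).

[16] M. Sellke, Commun. Pure Appl. Math. **77**, 4065 (2024).

[17] G. Ben Arous, A. Dembo and A. Guionnet, Probab. Theory Relat. Fields **136**, 619 (2006).

[18] E. Subag, Commun. Pure Appl. Math. **74**, 1021 (2021).

[19] M. Bayati, M. Lelarge and A. Montanari, Ann. Appl. Probab. **25**, 753 (2015); C. Jones and L. Pesenti, arXiv:2404.07881.

[20] J. Friedman and A. Wigderson, Combinatorica **15**, 43 (1995).

[21] A. Guionnet and C. Mazza, Probab. Theory Relat. Fields **131**, 493 (2005).

[22] A. El Alaoui, A. Montanari and M. Sellke, Ann. Probab. **49**, 2922 (2021); B. Huang and M. Sellke, Commun. Pure Appl. Math. **78**, 60 (2025).

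[23] J. M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973).

[24] A. H. Frink, Bull. Amer. Math. Soc. **43**, 133 (1937).
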